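# Partial mean field limits for spin glasses with an arbitrary core

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the free energy of a mixed $p$-spin glass with an arbitrary reference measure. The measure may describe any network of strong interactions or hard constraints, and it needs no product structure or symmetry. We keep this core unchanged and replace the weak random links by a Brownian external field, under which the configuration has to be localized in shrinking balls. The two free energies agree to leading order, uniformly in the core and in the dimension. This yields the expected maximum of a mixed $p$-spin field over an arbitrary closed subset of the sphere. We also show that the usual Parisi formula fails in this generality, but holds after the configuration space is cut into polynomially many pieces.

## 1 Introduction

The mean field theory of spin glasses goes back to Sherrington and Kirkpatrick [19]. In the classical setting, $\mu$ is the uniform measure on the cube $\{\pm N^{-1/2}\}^N$, the Hamiltonian $H$ is a centred Gaussian field with covariance $\xi(\langle\sigma,\sigma'\rangle)$, and one asks for the free energy
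$$F=\mathbb E\log\int e^{\sqrt N H(\sigma)}\,\mu(d\sigma).\tag{1.1}$$
Parisi [18] predicted that
$$F=\inf_\zeta P(\zeta)+o(N),\tag{1.2}$$
where $P(\zeta)$ is computed from a system in which the spins feel only a Gaussian external field. The upper bound is due to Guerra [11], and the lower bound to Talagrand [20] and Panchenko [16].

Guerra's interpolation makes no use of the form of $\mu$, but the proofs of the lower bound do. They cover product measures [15, 17] and spheres [21]. Recent work has removed the convexity assumption on the covariance for several species of Ising spins [4, 6], for products of spheres [7] and for vector spins [3]. There, too, $\mu$ is a product measure, possibly conditioned on the empirical distribution of the spins, or is rotation invariant.

Many systems are not of this type. If the spins also interact through strong links, then $\mu$ is the Gibbs measure of those links. A finite-range interaction on a lattice can be cut into independent blocks, but an interaction on an expander cannot. The same obstacle appears when $H$ is maximized over a code, over the solutions of a constraint satisfaction problem, or over a general subset of the sphere. To our knowledge, identifying (1.1) for general $\mu$ has remained an open problem. The answer cannot be (1.2), as Example 4.1 shows.

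We solve this problem with the idea of a *partial mean field system*, which Chong and Klüppelberg [8] introduced for stochastic differential equations on networks. They divide the links into a strong core and a weak periphery, keep the core exactly, and replace only the periphery by a mean field. They then compare the two systems at finite size, without using an empirical measure. Here the core is $\mu$ and the periphery is $H$. The weak links have mean zero, so the mean field is a Gaussian field, and the quantity replaced by its expectation is the overlap.

Section 2 defines the partial mean field system. Our first main result, Theorem 3.1, says that it has the same free energy as the spin glass, and Corollary 3.4 is its zero-temperature version. The second main result, Theorem 4.2, is the correct form of (1.2) for general $\mu$. All proofs are collected in Section 5.

Several ingredients come from earlier work.

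- For product measures, formulas that express the free energy as a supremum over Brownian martingales are due to Mourrat [14]; see also [3, 4, 5].
- We use the Hamilton–Jacobi point of view of [12, 13], the control representation of [1] and an adaptive interpolation path as in [2].
- Our overlap estimate is of the type obtained in [12]. Its proof combines the integration by parts of [10] with a covariance bound familiar from stochastic localization [9].
- The closest work is [3, 4]. It shows that prescribing the empirical distribution of the spins, which makes a symmetry group act transitively, regularizes the free energy.

A general core has neither exchangeable spins nor symmetries. We prescribe the law of the entire configuration instead. The main new step, Lemma 5.7, shows that every measure has a subset of non-negligible mass on which this costs nothing to leading order.

## 2 The model

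We use the following notation.

| Symbol | Meaning |
|---|---|
| $\langle\cdot,\cdot\rangle$ | the Euclidean scalar product |
| $\mathrm{ball}(c,a)$ | the closed ball with centre $c$ and *squared* radius $a$ |
| $\preceq$ | the order of quadratic forms |
| $B$ | a standard Brownian motion in $\mathbb R^d$ |
| $C,\ C_n$ | constants depending only on $\xi$, respectively on $\xi$ and $n$ |

The spin glass is specified by three objects.

- The *core* is a probability measure $\mu$ whose support $\Sigma$ is a finite subset of the unit sphere of $\mathbb R^d$.
- The *periphery* is a centred Gaussian field $H$ on this sphere with covariance $\xi(\langle\sigma,\sigma'\rangle)$. Here $\xi(q)=\sum_{p\ge1}\xi_pq^p$ is not linear, $\xi_p\ge0$ and $\sum_p p^2\xi_p<\infty$.
- The number $N\ge1$ is the large parameter. It need not be related to $d$.

For nonempty $A\subseteq\Sigma$ we put
$$F(A)=\mathbb E\log\int_Ae^{\sqrt NH(\sigma)}\,\mu(d\sigma).$$

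Let $L=\xi'(1)$. Let $\gamma:[0,L]\to[0,1]$ be the inverse of $\xi'$, with $\gamma=0$ on $[0,\xi'(0)]$. Set $\alpha=1-\gamma$ on $[0,L]$ and $\alpha=0$ afterwards. Then, for $0\le t\le L$,
$$\xi^*(t):=\max_{0\le q\le1}\big(qt-\xi(q)\big)=\int_0^t\gamma,\qquad\int_0^\infty\alpha=\xi(1).\tag{2.1}$$

We now describe the *partial mean field system*. A *schedule* consists of times $0=t_0<\dots<t_m=T$ and numbers $1\ge a_0\ge\dots\ge a_{m-1}>0$. We write $a(t)=a_j$ on $[t_j,t_{j+1})$ and $a(t)=0$ for $t\ge T$. The schedule is *admissible* if
$$\int_t^\infty a\le\int_t^\infty\alpha\qquad\text{for all }t\ge0.\tag{2.2}$$
This forces $T\le L$.

A *strategy* chooses at each time $t_j$, $j<m$, a centre $c_j\in\mathbb R^d$ that depends measurably on the path of $B$ up to that time. Its payoff on $A$ is
$$\Pi(A)=\log\int_{A\cap\bigcap_j\mathrm{ball}(c_j,a_j)}e^{\sqrt N\langle\sigma,B_T\rangle}\,\mu(d\sigma),\tag{2.3}$$
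with $\log0=-\infty$. The partial mean field free energy is
$$V(A)=\sup_{a\text{ admissible}}V(a;A),\qquad V(a;A)=\sup_{\text{strategies}}\mathbb E\,\Pi(A).\tag{2.4}$$

The core enters (2.3) unchanged, while the field is linear in $\sigma$. The periphery survives only through (2.2), which says how quickly the configuration must be localized while the field is being revealed.

## 3 The partial mean field limit

**Theorem 3.1.** *There is a function $\varepsilon(N)\to0$, depending only on $\xi$, such that for every $d$ and every core $\mu$,*
$$|F(\Sigma)-V(\Sigma)|\le\varepsilon(N)N.$$

**Remark 3.2.**

1. The schedule $a=1$ on $[0,\xi(1))$ is admissible by (2.1). With $c_0=0$ it imposes no restriction, so Jensen's inequality gives $V(\Sigma)\ge0$. Likewise $F(\Sigma)\ge0$.
2. The quantities $V(a;\Sigma)$ do not involve $\xi$. The response of a core to linear fields therefore determines its free energy for all mixtures at once.
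3. As in [8], the reduced system still contains the core, so it is only as explicit as the core permits. Our proof gives no rate for $\varepsilon(N)$, and we do not treat covariances that depend on several overlaps.

### 3.1 Core–periphery networks of Ising spins

**Example 3.3.** Let $H^{\mathrm C}:\{\pm1\}^N\to[-\infty,\infty)$ be any function that is not identically $-\infty$. It may be a ferromagnet or a spin glass on any graph, or it may encode hard constraints. Take $\sigma=s/\sqrt N$, $\mu\propto e^{H^{\mathrm C}}$ and $\xi(q)=\beta^2q^2/2$, so that $\alpha(t)=(1-t/\beta^2)_+$. For independent standard Gaussians $g_{ij}$, Theorem 3.1 gives
$$\mathbb E\log\sum_se^{H^{\mathrm C}(s)+\frac\beta{\sqrt N}\sum_{i<j}g_{ij}s_is_j}=\sup\,\mathbb E\log\sum_{s\,:\ s/\sqrt N\text{ in all balls}}e^{H^{\mathrm C}(s)+\langle s,B_T\rangle}+o(N).$$
The supremum runs over admissible schedules and strategies. The error is uniform in $H^{\mathrm C}$, so a random core independent of $(g_{ij})$ is covered by conditioning.

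### 3.2 Maxima over arbitrary sets

For a nonempty closed subset $S$ of the unit sphere, define
$$w(a;S)=\sup_{\text{strategies}}\mathbb E\max\Big\{\langle\sigma,B_T\rangle:\ \sigma\in S\cap\bigcap_j\mathrm{ball}(c_j,a_j)\Big\}.$$
This is a Gaussian width in which the maximizer must be located progressively. Let $w_\xi(S)$ be its supremum over admissible schedules.

**Corollary 3.4.** *Uniformly over nonempty closed subsets $S$ of the unit sphere of $\mathbb R^d$,*
$$\mathbb E\max_SH=w_\xi(S)+o(\sqrt d),\qquad d\to\infty.$$
*For finite $S$ the error is also $o(\sqrt{\log|S|})$ as $|S|\to\infty$, uniformly in $d$.*

Generic chaining determines the left-hand side up to a constant factor. Corollary 3.4 gives the sharp constant whenever the maximum has order $\sqrt d$ or $\sqrt{\log|S|}$.

## 4 The Parisi formula

Let $\zeta:[0,L)\to(0,1]$ be a nondecreasing step function, equal to $\zeta_\ell$ on $[t_{\ell-1},t_\ell)$. For nonempty $A\subseteq\Sigma$ define
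$$\Psi(L,y)=\log\int_Ae^{\sqrt N\langle\sigma,y\rangle}\mu(d\sigma),\qquad\Psi(t,y)=\frac1{\zeta_\ell}\log\mathbb E\,e^{\zeta_\ell\Psi(t_\ell,\,y+B_{t_\ell-t})}\tag{4.1}$$
for $t\in[t_{\ell-1},t_\ell)$. The Parisi functional of the core and its infimum are
$$P(\zeta;A)=\Psi(0,0)-\frac N2\int_0^L\zeta\gamma,\qquad P(A)=\inf_\zeta P(\zeta;A).$$
For the uniform measure on the cube this is the functional in (1.2), written in the variable $t=\xi'(q)$. In general $P(\Sigma)$ is too large.

**Example 4.1.** Let $\Sigma=\{e_1,\dots,e_d\}$ be orthonormal, and let $A=\Sigma\setminus\{e_1\}$ carry the mass $e^{-N\xi(1)/2}$, spread uniformly. Jensen's inequality gives $F(A)\le0$ and $F(\{e_1\})\le0$. Hence $F(\Sigma)=O(\sqrt N)$ by Lemma 5.1(2) below.

On the other hand, $\Psi(0,0)\ge\mathbb E\Psi(L,B_L)$. Let $N$ be large, and $d$ large in terms of $N$. The law of large numbers and (2.1) give the first inequality below, and a direct computation gives the second:
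$$P(\zeta;A)\ge\frac N2\int_0^L(1-\zeta)\gamma-1,\qquad P(\zeta;\{e_1\})\ge\frac N2\int_0^L\zeta\alpha-1.$$
Since $P(\zeta;\cdot)$ is monotone, averaging them shows that $P(\Sigma)\ge\frac N4\int_0^L\min(\alpha,\gamma)-1$. This is of order $N$.

The two parts of this example need different order parameters $\zeta$. The next theorem shows that this is the only obstruction.

**Theorem 4.2.** *The following statements hold as $N\to\infty$, uniformly in $d$ and $\mu$.*

1. *With the minimum taken over all partitions of $\Sigma$ into at most $N^3$ nonempty sets,*
$$F(\Sigma)=\min_{(A_i)}\ \max_i\ P(A_i)+o(N).$$
2. *If $\mu$ is uniform and a group of orthogonal maps acts transitively on $\Sigma$, then $F(\Sigma)=P(\Sigma)+o(N)$.*

Part 2 applies, for instance, to every binary linear code. It is the part nearest to [3], where the group permutes the sites.

## 5 Proofs

We use two classical inequalities for a $K$-Lipschitz function $f$ on a Euclidean space.

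- Under the standard Gaussian measure, $\mathbb Ee^{\kappa(f-\mathbb Ef)}\le e^{\kappa^2K^2/2}$ for all real $\kappa$.
- Under a probability density proportional to $e^{-|z|^2/2-U(z)}$ with $U$ convex, $\operatorname{Var}f\le K^2$. This follows from the Brascamp–Lieb inequality.

The functionals $F$, $V$ and $P$ are nondecreasing in $A$. Multiplying $\mu$ by a constant adds the logarithm of that constant to each of them.

**Lemma 5.1.**

1. *For every schedule, every strategy and $\kappa>0$,* $\ \mathbb Ee^{\kappa(\Pi(A)-V(a;A))}\le e^{\kappa^2NT/2}$.
2. *If $\Sigma=A_1\cup\dots\cup A_J$, then $F(\Sigma)\le\max_iF(A_i)+\log J+\sqrt{2NL\log J}$. The same holds for $V$.*
3. *For every schedule, admissible or not,*
$$V(A)\ge V(a;A)-\frac N2\Gamma(a),\qquad\Gamma(a):=\max_{t\ge0}\int_t^\infty(a-\alpha).$$

**Proof.** (1) Put $W_m(A,y)=\log\int_Ae^{\sqrt N\langle\sigma,y\rangle}d\mu$ and
$$W_j(A,y)=\max_c\ \mathbb E\,W_{j+1}\big(A\cap\mathrm{ball}(c,a_j),\,y+B_{t_{j+1}-t_j}\big).$$
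The maximum involves only finitely many sets, and backward induction gives $V(a;A)=W_0(A,0)$. For nonempty $A$, the function $W_j(A,\cdot)$ is finite and $\sqrt N$-Lipschitz.

Along any strategy, evaluate $W_j$ at $B_{t_j}$ and at the set left by the first $j$ balls. By Gaussian concentration, the conditional expectation of $e^{\kappa W_{j+1}}$ given the path up to $t_j$ is at most $e^{\kappa W_j+\kappa^2N(t_{j+1}-t_j)/2}$. Iterating proves (1).

(2) We have $\Pi(\Sigma)\le\max_i\Pi(A_i)+\log J$. Bound the exponential of the maximum by the sum of the exponentials, apply (1) with $T\le L$, and optimize over $\kappa$. For $F$, use Gaussian concentration and $\xi(1)\le L$ in the same way.

(3) Since $0\le\Gamma(a)<\int_0^\infty a$, there is $T'\in(0,T]$ with $\int_{T'}^\infty a=\Gamma(a)$. The schedule stopped at $T'$ is admissible.

Follow an optimal strategy for $a$. Let $\Pi_t$ be the logarithm of the integral of $e^{\sqrt N\langle\sigma,B_t\rangle}$ over the part of $A$ that remains at time $t$. Choosing a new ball cannot increase $\Pi_t$. Between two decisions, subtract from the exponent the centred term $\sqrt N\langle c_j,B_{t'}-B_t\rangle$. As $|\sigma-c_j|^2\le a_j$, Jensen's inequality shows that the expected increase from $t$ to $t'$ is at most $Na_j(t'-t)/2$. Stopping at $T'$ therefore loses at most $N\Gamma(a)/2$. ∎

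### Cascades

Write $H(\sigma)=\langle z_0,\iota(\sigma)\rangle$ on $\Sigma$, where $z_0$ is a finite-dimensional standard Gaussian vector. Let $z_1,\dots,z_k$ be further independent standard Gaussian vectors in $\mathbb R^d$. A *cascade* on $A$ is given by numbers $0<\zeta_1\le\dots\le\zeta_k\le\zeta_{k+1}=1$, coefficients $s_0,\dots,s_k$ and a function $\lambda:A\to\mathbb R$. We take $\lambda=0$ unless it is mentioned. Define
$$X_{k+1}=\sqrt N\Big(s_0H(\sigma)+\sum_{\ell=1}^ks_\ell\langle z_\ell,\sigma\rangle\Big)+\lambda(\sigma),$$
$$X_k=\log\int_Ae^{X_{k+1}}d\mu,\qquad X_{\ell-1}=\frac1{\zeta_\ell}\log\mathbb E_\ell\,e^{\zeta_\ell X_\ell}\quad(1\le\ell\le k).$$
Here $\mathbb E_\ell$ integrates $z_\ell$, and $\mathbb E_1$ also integrates $z_0$. The value of the cascade is the number $X=X_0$.

Put $b_\ell=1/\zeta_\ell$ and $D_\ell=\zeta_\ell(X_\ell-X_{\ell-1})$. The *cascade law* of $(z,\sigma)$ has density $\exp\sum_{\ell=1}^{k+1}D_\ell$ with respect to the Gaussian measure times $\mu|_A$. We write $\mathsf E$, $\mathsf{Var}$ and $\mathsf{Cov}$ for this law.

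Let $\mathcal F_0$ be trivial, let $\mathcal F_\ell$ be generated by $z_0,\dots,z_\ell$ for $1\le\ell\le k$, and let $\mathcal F_{k+1}$ include $\sigma$. Set
$$m_\ell=\mathsf E[\sigma\mid\mathcal F_\ell],\qquad p_\ell=\mathsf E|m_\ell|^2,\qquad R_\ell=\langle\sigma,\sigma'\rangle,$$
where $\sigma,\sigma'$ are conditionally independent copies given $\mathcal F_\ell$. Then $\mathsf ER_\ell=p_\ell$ and $0\le p_1\le\dots\le p_k\le1$.

The $X_\ell$ are smooth in $z$ and in the parameters. They are Lipschitz in $z$, and their derivatives grow at most polynomially in $z$. This justifies the differentiations and integrations by parts below.

**Lemma 5.2.** *Let $(s,b,\lambda)$ move along a straight line, with $b_{k+1}=1$, and denote derivatives by dots. Put $h=\dot X_{k+1}-\sum_{\ell\le k}\dot b_\ell D_\ell$. Then*
$$\dot X=\mathsf Eh,\qquad\ddot X=\sum_{\ell=1}^{k+1}\zeta_\ell\,\mathsf E\big(\mathsf E[h\mid\mathcal F_\ell]-\mathsf E[h\mid\mathcal F_{\ell-1}]\big)^2.$$
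*In particular, $X$ is convex in $(s,b,\lambda)$, and*
$$\zeta_1\mathsf{Var}\,h\le\ddot X\le\mathsf{Var}\,h.\tag{5.1}$$

**Proof.** Each $e^{D_\ell}$ is a conditional probability density. Differentiating its normalization gives $\mathsf E[\dot D_\ell\mid\mathcal F_{\ell-1}]=0$ and $\mathsf E[\ddot D_\ell+\dot D_\ell^2]=0$.

Now differentiate $X_{k+1}-X=\sum_\ell b_\ell D_\ell$. The first derivative reads $h-\dot X=\sum_\ell b_\ell\dot D_\ell$, which is a sum of martingale differences. The second reads $-\ddot X=\sum_\ell(2\dot b_\ell\dot D_\ell+b_\ell\ddot D_\ell)$. Taking expectations gives $\ddot X=\sum_\ell\zeta_\ell\mathsf E(b_\ell\dot D_\ell)^2$. ∎

**Lemma 5.3.** *Let $1\le\ell\le k$, $s_\ell>0$ and $h_\ell=\sqrt N\langle z_\ell,\sigma\rangle$. Then*
$$\mathsf E[h_\ell\mid\mathcal F_{\ell-1}]=Ns_\ell\Big(1-\sum_{j=\ell}^k(\zeta_{j+1}-\zeta_j)\,\mathsf E\big[|m_j|^2\mid\mathcal F_{\ell-1}\big]\Big),\tag{5.2}$$
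$$\mathsf E\big[\mathsf{Cov}(\sigma\mid\mathcal F_\ell)\mid\mathcal F_{\ell-1}\big]\preceq\frac{\mathrm I}{N\zeta_1^2s_\ell^2}.\tag{5.3}$$
*Moreover,*
$$\partial_{s_0}X=Ns_0\Big(\xi(1)-\sum_{j=1}^k(\zeta_{j+1}-\zeta_j)\,\mathsf E\xi(R_j)\Big).\tag{5.4}$$

**Proof.** For the cascade formed by the levels after $\ell$, a shift of $z_\ell$ is a change of $\lambda$. Lemma 5.2 therefore gives the following derivatives in $z_\ell$:
$$\nabla X_\ell=\sqrt Ns_\ell m_\ell,\qquad\nabla^2X_\ell=Ns_\ell^2\sum_{j=\ell+1}^{k+1}\zeta_j\,\mathsf E\big[(m_j-m_{j-1})^{\otimes2}\mid\mathcal F_\ell\big].$$
Given $\mathcal F_{\ell-1}$, the density of level $\ell$ depends on $z_\ell$ through $e^{\zeta_\ell X_\ell-|z_\ell|^2/2}$. Integration by parts yields
$$s_\ell\,\mathsf E[h_\ell\mid\mathcal F_{\ell-1}]=\mathsf E\big[\operatorname{tr}\nabla^2X_\ell+\zeta_\ell|\nabla X_\ell|^2\mid\mathcal F_{\ell-1}\big].$$
Summation by parts and $|m_{k+1}|=1$ turn this into (5.2). The same computation with $z_0$ and $\iota(\sigma)$ gives (5.4), because $|\mathsf E[\iota(\sigma)\mid\mathcal F_j]|^2=\mathsf E[\xi(R_j)\mid\mathcal F_j]$.

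The Fisher information matrix of this density is nonnegative, and by integration by parts it equals $\mathrm I-\zeta_\ell\mathsf E[\nabla^2X_\ell\mid\mathcal F_{\ell-1}]$. Since $\nabla^2X_\ell\succeq Ns_\ell^2\zeta_1\mathsf{Cov}(\sigma\mid\mathcal F_\ell)$, we obtain (5.3). ∎

When $s_0=0$ and $s_\ell^2=t_\ell-t_{\ell-1}$, the value $X$ is $\Psi(0,0)$ from (4.1). We recall the standard continuous-time description of this case. Between the jumps of $\zeta$,
$$\partial_t\Psi+\tfrac12\big(\Delta\Psi+\zeta|\nabla\Psi|^2\big)=0.\tag{5.5}$$
The gradient $\nabla\Psi$ is Lipschitz and bounded by $\sqrt N$. Let $Y$ be the strong solution of
$$dY_t=dB_t+\sqrt N\zeta(t)M_t\,dt,\qquad M_t=N^{-1/2}\nabla\Psi(t,Y_t),\qquad Y_0=0.\tag{5.6}$$
Given $B$, sample $\sigma$ from the probability measure proportional to $e^{\sqrt N\langle\sigma,Y_L\rangle}\mu|_A$. By Itô's formula, $M$ is the martingale of conditional means of $\sigma$, and
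$$d\Psi(t,Y_t)=\sqrt N\langle M_t,dB_t\rangle+\frac N2\zeta(t)|M_t|^2dt.\tag{5.7}$$
By Girsanov's theorem, $\sigma$ and the normalized increments of $Y$ have the cascade law. This also holds for any refinement of the partition. Lemma 5.2 and (5.7) now give
$$\frac{\partial X}{\partial\zeta_\ell}=\frac{\mathsf ED_\ell}{\zeta_\ell^2}=\frac N2\int_{t_{\ell-1}}^{t_\ell}\mathsf E|M_t|^2dt.\tag{5.8}$$
In particular,
$$|P(\zeta;A)-P(\zeta';A)|\le\frac N2\int_0^L|\zeta-\zeta'|.\tag{5.9}$$

### Upper bounds for all sets

**Lemma 5.4.** *We have $V(A)\le P(A)$ for every nonempty $A$.*

**Proof.** Fix $\zeta$, an admissible schedule and a strategy. Let $e_j=c_j/|c_j|$, with $e_j=0$ if $c_j=0$. A unit vector $\sigma\in\mathrm{ball}(c_j,a_j)$ satisfies $2\langle\sigma,c_j\rangle\ge1-a_j+|c_j|^2$, and hence $\langle\sigma,e_j\rangle\ge\sqrt{1-a_j}$.

Put $v_t=\sqrt{N(1-a_j)}\,e_j$ on the $j$-th interval of the schedule, and $Z_t=B_t+\int_0^t\zeta v$. By (5.5), the drift of $\Psi(t,Z_t)$ is
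$$\zeta\big(\langle\nabla\Psi,v\rangle-\tfrac12|\nabla\Psi|^2\big)\le\tfrac12\zeta|v|^2.$$
Therefore $\Psi(0,0)\ge\mathbb E\Psi(T,Z_T)-\frac N2\int_0^T\zeta(1-a)$.

The reverse Minkowski inequality in $L^{\zeta_\ell}$, applied on each interval of (4.1), gives
$$\Psi(T,y)\ge\Psi(L,y)+\frac N2\int_T^L\zeta.$$
Restricting the integral in $\Psi(L,Z_T)$ to the chosen balls gives
$$\Psi(L,Z_T)\ge\Pi(A)+N\int_0^T\zeta(1-a).$$
Together these show that $P(\zeta;A)\ge\mathbb E\Pi(A)+\frac N2\int_0^L\zeta(\alpha-a)$. The last integral is nonnegative by (2.2), since $\zeta$ is a nonnegative combination of functions $\mathbf 1_{[t,L)}$. ∎

To treat $F$, fix $n\ge4$ and take $k=n-1$ and $\zeta_\ell=\ell/n$. We use the coordinates $u=s_0^2$ and $r_j=s_1^2+\dots+s_j^2$, and set
$$\Phi(u,r)=\frac N2\big(u\xi(1)+r_k\big)-X.$$
By (5.2) and (5.4),
$$\partial_{r_j}\Phi=\frac N{2n}p_j,\qquad\partial_u\Phi=\frac N{2n}\sum_{j=1}^k\mathsf E\xi(R_j).\tag{5.10}$$

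This function connects $F$ with $P$. At one end, Jensen's inequality and Gaussian concentration give
$$0\le\frac N2\xi(1)-\Phi(1,0)-F(A)\le\frac{N\xi(1)}{2n}.\tag{5.11}$$
At the other end, suppose $r_k\le L$ and let $\zeta^r(t)=(1+\#\{j:r_j\le t\})/n$. The interval $[r_k,L)$, on which $\zeta^r=1$, contributes exactly $N(L-r_k)/2$ to $\Psi(0,0)$. With (2.1) we get
$$P(\zeta^r;A)=\frac N2\xi(1)-\Phi(0,r)+\frac N{2n}\sum_{j=1}^k\xi^*(r_j).\tag{5.12}$$

The next estimate allows us to replace the overlaps in (5.10) by their means, whatever the core.

**Lemma 5.5.** *If $s_1,\dots,s_k\ge1/(2n)$, then*
$$\Big|\frac1N\partial_u\Phi-\frac1{2n}\sum_{j=1}^k\xi(p_j)\Big|\le\frac Cn+\frac{C_n}N+\frac{C_n}{N^2}\sum_{\ell=1}^k\partial_{s_\ell}^2X.$$

**Proof.** Let $j\le k-2$ and $K=\mathsf{Cov}(\sigma\mid\mathcal F_j)$. Since $\operatorname{tr}K+|m_j|^2=1$,
$$\mathsf{Var}(R_j\mid\mathcal F_j)=\operatorname{tr}K^2+2\langle m_j,Km_j\rangle\le2\|K\|_{\mathrm{op}}.$$
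Write
$$K=\mathsf{Cov}(m_{j+1}\mid\mathcal F_j)+\mathsf E[\mathsf{Cov}(\sigma\mid\mathcal F_{j+1})\mid\mathcal F_j].$$
Bound the first term by its trace and the second by (5.3). This gives
$$\mathsf E\,\mathsf{Var}(R_j\mid\mathcal F_j)\le2(p_{j+1}-p_j)+C_n/N.$$

It remains to control $\mathsf E[R_j\mid\mathcal F_j]=|m_j|^2$. Put $U_j=\mathsf E[|m_{j+1}|^2\mid\mathcal F_j]$. The difference $U_j-|m_j|^2$ lies in $[0,1]$ and has mean $p_{j+1}-p_j$, so its variance is at most this mean. Subtracting two instances of (5.2) gives
$$U_j=\frac nN\,\mathsf E\Big[\frac{h_{j+2}}{s_{j+2}}-\frac{h_{j+1}}{s_{j+1}}\ \Big|\ \mathcal F_j\Big].$$
By (5.1), $\mathsf{Var}\,h_\ell\le n\,\partial_{s_\ell}^2X$. Altogether,
$$\mathsf{Var}\,R_j\le4(p_{j+1}-p_j)+\frac{C_n}N+\frac{C_n}{N^2}\sum_{\ell=1}^k\partial_{s_\ell}^2X.$$
The increments $p_{j+1}-p_j$ sum to at most $1$, and $\mathsf{Var}\,R_j\le1$ for the two remaining indices. Finally, Taylor's formula gives $|\mathsf E\xi(R_j)-\xi(p_j)|\le\frac12\xi''(1)\mathsf{Var}\,R_j$. Now use (5.10). ∎

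We deduce Guerra's bound in the uniform form that we need.

**Lemma 5.6.** *We have $F(A)\le P(A)+o(N)$, uniformly in $d$, $\mu$ and $A$.*

**Proof.** Fix $0\le r_1\le\dots\le r_k\le L$. Let $\omega_1,\dots,\omega_k$ be independent and uniform on $[n^{-2},2n^{-2}]$, and put $\rho_j=\omega_1+\dots+\omega_j\le2/n$. Consider the path $r(u)=\rho+(1-u)r$, $0\le u\le1$.

At each $u$, the average of $\partial_{s_\ell}^2X$ over $\omega_\ell$ is at most $C_nN$. Indeed, this derivative is nonnegative, $s_\ell\le C$, and $|\partial_{s_\ell}X|\le Ns_\ell$ by (5.2).

Since $\xi(p_j)-r_jp_j\ge-\xi^*(r_j)$, Lemma 5.5 and (5.10) show that the average of $\frac d{du}\Phi(u,r(u))$ is at least
$$-\frac N{2n}\sum_j\xi^*(r_j)-\frac{CN}n-C_n.$$
Integrate over $u$ and remove $\rho$ at both ends, at a cost of at most $CN/n$ by (5.10). Then (5.11) and (5.12) give
$$F(A)\le P(\zeta^r;A)+CN/n+C_n.$$
For any $\zeta$, the function $\lceil n\zeta\rceil/n$ has the form $\zeta^r$. By (5.9) we obtain $F(A)\le P(A)+CN/n+C_n$, and $n$ is arbitrary. ∎

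### Regular sets

For fixed $n\ge4$ we consider two families of cascades. Each has a parameter $\theta$ in a compact convex set with nonempty interior.

- **Family I** has $k=n-1$, $\zeta_\ell=\ell/n$ and $\theta=(s_0,\dots,s_k)\in[0,2]\times[\frac1{2n},L+2]^k$.
- **Family II** has $k=n$, $s_0=0$, $s_\ell=\sqrt{L/n}$ for $\ell\ge1$, and $\theta=(b_1,\dots,b_n)$ with $n\ge b_1\ge\dots\ge b_n\ge1$.

Write $X(\theta;A,\lambda)$ for the value, and $X(\theta;A)$ when $\lambda=0$. By (5.2), (5.4) and (5.8), it is $C_nN$-Lipschitz in $\theta$. The constant is uniform in $A$ and $\lambda$, as $\lambda$ can be absorbed into $\mu$. Jensen's inequality gives
$$\log\mu(A)\le X(\theta;A)\le\log\mu(A)+C_nN.\tag{5.13}$$

**Lemma 5.7.** *Fix $n$ and any sequence of cores $\mu_N$ with $N\to\infty$. Along a subsequence there are sets $A_N$ with $\mu_N(A_N)\ge1/N$ for which the following holds in both families.*

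1. *$X(\cdot\,;A_N)/N$ converges uniformly to a function $f$ that is continuously differentiable up to the boundary.*
2. *For every interior point $\theta$ there are $\theta_N\to\theta$ with*
$$\nabla X(\theta_N;A_N)/N\to\nabla f(\theta),\qquad\operatorname{tr}\nabla^2X(\theta_N;A_N)=o(N^2).$$

*Under the assumption of Theorem 4.2(2), one can take for $A_N$ the whole support.*

**Proof.** *Step 1: prescribing the law of $\sigma$.* For any nonempty $A$, let $\nu=\mu(\cdot\mid A)$ and
$$\widehat X(\theta;A)=\inf_\lambda\Big(X(\theta;A,\lambda)-\int\lambda\,d\nu\Big).$$
We claim that
$$0\preceq\nabla^2\widehat X(\theta;A)\preceq C_nN\,\mathrm I.\tag{5.14}$$

The expression in brackets is unchanged when a constant is added to $\lambda$. Modulo constants it is coercive, because $X(\theta;A,\lambda)\ge\max\lambda+\min_\sigma\log\mu(\{\sigma\})$. Modulo constants, its Hessian in $\lambda$ is also positive definite, by (5.1). So the minimizer exists, and it depends smoothly on $\theta$ by the implicit function theorem. Joint convexity gives the lower bound in (5.14).

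For the upper bound, consider the cascade law at the minimizer $\lambda$. Given $\sigma$, the density of $z$ is proportional to
$$\exp\Big(-\frac{|z|^2}2+X_{k+1}-\sum_{\ell=1}^k(\zeta_{\ell+1}-\zeta_\ell)X_\ell\Big).$$
Here $X_{k+1}$ is affine in $z$, and each $X_\ell$ is convex in $z$ by Hölder's inequality. The Brascamp–Lieb inequality therefore applies.

Let $\dot\theta$ be a unit vector, and let $h$ be the variable of Lemma 5.2 for the direction $(\dot\theta,0)$. All the $X_\ell$ are $C_n\sqrt N$-Lipschitz in $z$, and so is $h$. Hence $\mathsf{Var}(h\mid\sigma)\le C_nN$.

Now choose $\dot\lambda(\sigma)=-\mathsf E[h\mid\sigma]$. By (5.1), the second derivative of $X$ in the direction $(\dot\theta,\dot\lambda)$ is at most $\mathsf E\,\mathsf{Var}(h\mid\sigma)\le C_nN$. Along this line the expression in brackets lies above $\widehat X$ and touches it at the starting point. This proves (5.14).

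*Step 2: choice of the set.* Fix $\eta\in(0,1)$ and a finite $\eta$-net $\mathcal N$ of the two parameter sets. Start with $A=\Sigma$. Suppose some $A'\subseteq A$ has $\mu(A')\ge\eta\mu(A)$ and $X(\theta;A')\le X(\theta;A)-\eta N$ at a point of $\mathcal N$. Then replace $A$ by $A'$ and repeat.

After $j$ replacements, monotonicity and (5.13) give
$$|\mathcal N|\,j\log\eta\le\sum_{\theta\in\mathcal N}X(\theta;A)\le|\mathcal N|C_nN-j\eta N.$$
For large $N$ this bounds $j$ in terms of $n$ and $\eta$. The procedure therefore stops at a set with $\mu(A)\ge c(n,\eta)>0$. By the Lipschitz bound, this set satisfies, for all $\theta$,
$$X(\theta;A')\ge X(\theta;A)-C_n\eta N\qquad\text{whenever }A'\subseteq A,\ \nu(A')\ge\eta.\tag{5.15}$$

*Step 3: on this set $X$ is close to $\widehat X$.* Given $\lambda$, let $\lambda^\downarrow$ be its decreasing rearrangement on $(0,1)$ under $\nu$. The set $A_y=\{\lambda\ge\lambda^\downarrow(y)\}$ has $\nu(A_y)\ge y$, and
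$$X(\theta;A,\lambda)\ge\lambda^\downarrow(y)+X(\theta;A_y).$$
For $y\ge\eta$ apply (5.15). For $y<\eta$, (5.13) gives $X(\theta;A_y)\ge X(\theta;A)+\log y-C_nN$. Integrating over $y$ and minimizing over $\lambda$ yields
$$X(\theta;A)-C_n\eta N-1\le\widehat X(\theta;A)\le X(\theta;A).$$

*Step 4: the limit.* Let $\eta=\eta_N$ tend to zero so slowly that Step 2 applies and $c(n,\eta_N)\ge1/N$. The functions $\widehat X/N$ are bounded and uniformly Lipschitz. By (5.14) and the Arzelà–Ascoli theorem, a subsequence converges uniformly together with its gradients. Step 3 now gives (1).

For (2), average over the cube of side $N^{-1/2}$ centred at $\theta$. The Lipschitz bound shows that the average of $\operatorname{tr}\nabla^2X$ is at most $C_nN^{3/2}$, so some point $\theta_N$ of the cube satisfies this bound. The gradients converge because $X/N$ is convex and its limit is differentiable.

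In the transitive case, the law of $\sigma$ under the cascade with $A=\Sigma$ and $\lambda=0$ is invariant, and so equals $\mu$. By Lemma 5.2, $\lambda=0$ is then the minimizer in Step 1. Thus $\widehat X=X$, and Steps 2 and 3 are not needed. ∎

### Lower bounds on regular sets

In the next two lemmas $A=A_N$ is as in Lemma 5.7, and limits are taken along its subsequence.

**Lemma 5.8.** *We have $F(A_N)\ge P(A_N)-CN/n-o(N)$.*

**Proof.** Use Family I. Let $\varphi(u,r)$ be the limit of $\Phi/N$, and put $q_j=2n\,\partial_{r_j}\varphi$. In the interior of the parameter set, the $q_j$ are continuous. There, by (5.10) and Lemmas 5.5 and 5.7(2),
$$0\le q_1\le\dots\le q_k\le1,\qquad\partial_u\varphi\le\frac1{2n}\sum_j\xi(q_j)+\frac Cn.$$

By Peano's theorem we can solve
$$r_j'(u)=-\xi'\big(q_j(u,r(u))\big),\qquad r_j(1)=j/n^2,$$
backwards from $u=1$. As $u$ decreases, each increment $r_j-r_{j-1}$, with $r_0=0$, grows at a rate in $[0,L]$. The solution thus stays in the interior for all $u\in(0,1]$ and has a limit at $u=0$. Along it,
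$$\frac d{du}\varphi(u,r(u))\le-\frac1{2n}\sum_j\xi^*\big(\xi'(q_j)\big)+\frac Cn.$$

Put $\bar r_j=\int_0^1\xi'(q_j)\,du\in[0,L]$. Integration and the convexity of $\xi^*$ give
$$\varphi(1,r(1))\le\varphi(0,r(1)+\bar r)-\frac1{2n}\sum_j\xi^*(\bar r_j)+\frac Cn.$$
Return to finite $N$ and remove $r(1)$ on both sides, at a cost of at most $CN/n$ by (5.10). Then (5.11) and (5.12) show that $F(A_N)\ge P(\zeta^{\bar r};A_N)-CN/n-o(N)$. ∎

**Lemma 5.9.** *We have $V(A_N)\ge P(A_N)-CN/n-o(N)$.*

**Proof.** *Step 1: the order parameter.* Use Family II, with $t_j=jL/n$. Regard $f$ as a function on
$$\mathcal Z=\{1/n\le\zeta_1\le\dots\le\zeta_n\le1\},$$
and identify vectors with step functions on the intervals $[t_{j-1},t_j)$. Define $g=g(\zeta)$ by $\partial_{\zeta_j}f=\frac L{2n}g_j$.

At a minimizer $\zeta^*$ of $f(\zeta)-\frac12\int\zeta\gamma$, we have $\int(\zeta-\zeta^*)(g(\zeta^*)-\gamma)\ge0$ for all $\zeta\in\mathcal Z$. By continuity, there is an interior point $\zeta^\circ$ such that, with $g=g(\zeta^\circ)$,
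$$\int_0^L\zeta(\gamma-g)\le I+\frac1n\quad\text{for all }\zeta\in\mathcal Z,\qquad I:=\int_0^L\zeta^\circ(\gamma-g).$$
Testing with $\zeta=\frac1n+(1-\frac1n)\mathbf 1_{[t_j,L)}$ for $0\le j\le n$, and using $|\gamma-g|\le1$, gives
$$\int_t^L(\gamma-g)\le I+\frac Cn\qquad\text{for all }t\in[0,L].\tag{5.16}$$

*Step 2: concentration.* Take the points $\zeta^N\to\zeta^\circ$ provided by Lemma 5.7(2), and run the diffusion (5.6) with $\zeta^N$. By (5.1), $\mathsf{Var}\,D_j=o(N^2)$. The martingale term in (5.7) has variance $O(N)$. Together with (5.8), this shows that
$$\frac nL\int_{t_{j-1}}^{t_j}|M_t|^2dt\to g_j\quad\text{in }L^2.\tag{5.17}$$
In particular, $0\le g_1\le\dots\le g_n\le1$. Moreover, by (5.7),
$$\frac1N\big(\Psi(L,Y_L)-\Psi(0,0)\big)\to\frac12\int_0^L\zeta^\circ g\quad\text{in probability}.\tag{5.18}$$

Suppose $[t,t+\delta]$ lies within one interval of the partition. Make it a level of a refined cascade and apply (5.3). By orthogonality of martingale increments,
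$$\mathsf E\langle\sigma-M_t,M_t\rangle^2\le\frac{n^2}{N\delta}+\mathsf E|M_{t+\delta}|^2-\mathsf E|M_t|^2.$$
The remaining $t$ have measure at most $n\delta$, and for them the left-hand side is at most $1$. Its integral over $[0,L]$ is therefore at most $Ln^2/(N\delta)+(n+1)\delta$, which tends to zero for $\delta=N^{-1/2}$.

Put $\bar M_j=\frac nL\int_{t_{j-1}}^{t_j}M_t\,dt$. The last estimate and (5.17) give, in probability,
$$\langle\sigma,\bar M_j\rangle\to g_j,\qquad|\sigma-\bar M_j|^2\le\frac nL\int_{t_{j-1}}^{t_j}|\sigma-M_t|^2dt\to1-g_j.\tag{5.19}$$

*Step 3: the strategy.* Take the schedule with times $t_0,\dots,t_n$, with $a_0=1$, and with
$$a_j=\min(1,\,1-g_j+1/n),\qquad1\le j<n.$$
Choose $c_j=\bar M_j$ if $a_j<1$, and $c_j=0$ otherwise. This is a strategy because $Y$ is adapted to $B$. Since $g$ is monotone, $\int_0^L|a-(1-g)|\le2L/n$. So (5.16) gives
$$\Gamma(a)\le I+C/n.\tag{5.20}$$

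Let $G$ be the set of points of $A_N$ that lie in all the balls and satisfy $\langle\sigma,\bar M_j\rangle\le g_j+1/n$ for $1\le j\le n$. By (5.19), with probability tending to one, $G$ has conditional probability at least $1/2$ given $B$. On $G$, equation (5.6) gives
$$\sqrt N\langle\sigma,B_L\rangle\ge\sqrt N\langle\sigma,Y_L\rangle-N\int_0^L\zeta^Ng-\frac{NL}n.$$
Integrate the exponential over $G$ and use (5.18). With probability tending to one,
$$\Pi(A_N)\ge\Psi(0,0)-\frac N2\int_0^L\zeta^\circ g-\frac{CN}n.$$
By Lemma 5.1(1), the payoff exceeds $V(a;A_N)+N^{3/4}$ with probability tending to zero. Hence
$$V(a;A_N)\ge P(\zeta^N;A_N)+\frac N2I-\frac{CN}n-o(N).$$
Lemma 5.1(3) and (5.20) finish the proof. ∎

### Proofs of the main results

**Proof of Theorems 3.1 and 4.2.** Fix $\eta>0$. For all sufficiently large $N$, every core has a subset $A$ with
$$\mu(A)\ge1/N,\qquad P(A)\le\min\big(F(A),V(A)\big)+\eta N.\tag{5.21}$$
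Otherwise there would be a sequence of counterexamples with $N\to\infty$, and Lemmas 5.7–5.9 with $C/n<\eta$ would give a contradiction.

Apply (5.21) to $\mu$ and remove the resulting set. Apply it again to the normalized restriction of $\mu$ to what is left, and continue. The second inequality in (5.21) is unaffected by normalization.

After at most $\lceil LN^2\rceil$ steps, the remainder $A'$ is empty or has $\mu(A')\le e^{-LN}$. In the second case the choice $\zeta=1$ gives $P(A')\le-LN+NL/2\le0$. By monotonicity and Remark 3.2(1), we obtain for large $N$ a partition into at most $N^3$ sets with
$$\max_iP(A_i)\le\min\big(F(\Sigma),V(\Sigma)\big)+\eta N.$$

Conversely, for every partition into at most $N^3$ sets, Lemmas 5.1(2), 5.4 and 5.6 give
$$\max\big(F(\Sigma),V(\Sigma)\big)\le\max_iP(A_i)+o(N),$$
with a uniform error. Since $\eta$ is arbitrary, this proves Theorem 3.1 and Theorem 4.2(1).

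In the transitive case, the last sentence of Lemma 5.7 shows that (5.21) holds with $A=\Sigma$. Together with Lemma 5.6, this proves Theorem 4.2(2). ∎

**Proof of Corollary 3.4.** Let $S$ be finite and $\mu$ uniform on $S$. Then $F(S)/\sqrt N$ and $V(a;S)/\sqrt N$ are within $\log|S|/\sqrt N$ of $\mathbb E\max_SH$ and $w(a;S)$, respectively. Take $N=\beta^2\log|S|$ in Theorem 3.1. Letting $|S|\to\infty$ and then $\beta\to\infty$ proves the second assertion.

For closed $S$, fix $\delta\in(0,1)$ and choose a $\delta$-net $S'\subseteq S$ with at most $(3/\delta)^d$ points. Since $\mathbb E(H(\sigma)-H(\sigma'))^2\le L|\sigma-\sigma'|^2$, Dudley's entropy bound gives
$$0\le\mathbb E\max_SH-\mathbb E\max_{S'}H\le C\delta\sqrt{d\log(3/\delta)}.$$

Given an admissible $a$, enlarge every radius by $\delta$. If a radius reaches $1$, use the unit ball centred at the origin instead. The resulting schedule $a'$ satisfies $\Gamma(a')\le3L\delta$ and
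$$w(a;S')\le w(a;S)\le w(a';S')+\delta\sqrt{Ld}.$$
Apply Lemma 5.1(3) and Theorem 3.1 to the uniform measure on $S'$, with $N=d/\delta$. This yields
$$\frac1{\sqrt d}\Big|\mathbb E\max_SH-w_\xi(S)\Big|\le C\sqrt\delta\,\log(3/\delta)+\frac{\varepsilon(d/\delta)}{\sqrt\delta}.$$
Let $d\to\infty$ and then $\delta\to0$. ∎

## References

1. A. Auffinger and W.-K. Chen. The Parisi formula has a unique minimizer. *Comm. Math. Phys.* 335, 2015.
2. J. Barbier and N. Macris. The adaptive interpolation method: a simple scheme to prove replica formulas in Bayesian inference. *Probab. Theory Relat. Fields* 174, 2019.
3. J. Boursier, H.-B. Chen, F.-H. Ho, V. Issa and J.-C. Mourrat. Free energy of non-convex vector spin glasses. arXiv:2610.18744, 2026.
4. J. Boursier and J.-C. Mourrat. Free energy of non-convex multi-species Ising spin glasses with external fields. arXiv:2610.18350, 2026.
5. H.-B. Chen, V. Issa and J.-C. Mourrat. The convex structure of the Parisi formula for multi-species spin glasses. arXiv:2508.06397, 2025.
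6. H.-B. Chen, V. Issa and J.-C. Mourrat. Free energy of non-convex multi-species spin glasses with centered Ising spins. arXiv:2606.16636, 2026.
7. H.-B. Chen and J.-C. Mourrat. Free energy of non-convex multi-species spherical spin glasses. arXiv:2609.32710, 2026.
8. C. Chong and C. Klüppelberg. Partial mean field limits in heterogeneous networks. arXiv preprint, 2015.
9. R. Eldan. Taming correlations through entropy-efficient measure decompositions with applications to mean-field approximation. *Probab. Theory Relat. Fields* 176, 2020.
10. S. Ghirlanda and F. Guerra. General properties of overlap probability distributions in disordered spin systems. Towards Parisi ultrametricity. *J. Phys. A* 31, 1998.
11. F. Guerra. Broken replica symmetry bounds in the mean field spin glass model. *Comm. Math. Phys.* 233, 2003.
12. J.-C. Mourrat. Nonconvex interactions in mean-field spin glasses. *Probab. Math. Phys.* 2, 2021.
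13. J.-C. Mourrat. The Parisi formula is a Hamilton–Jacobi equation in Wasserstein space. *Canad. J. Math.* 74, 2022.
14. J.-C. Mourrat. Un-inverting the Parisi formula. arXiv preprint, 2023.
15. D. Panchenko. Free energy in the generalized Sherrington–Kirkpatrick mean field model. *Rev. Math. Phys.* 17, 2005.
16. D. Panchenko. The Parisi formula for mixed $p$-spin models. *Ann. Probab.* 42, 2014.
17. D. Panchenko. Free energy in the mixed $p$-spin models with vector spins. *Ann. Probab.* 46, 2018.
18. G. Parisi. Infinite number of order parameters for spin-glasses. *Phys. Rev. Lett.* 43, 1979.
19. D. Sherrington and S. Kirkpatrick. Solvable model of a spin-glass. *Phys. Rev. Lett.* 35, 1975.
20. M. Talagrand. The Parisi formula. *Ann. of Math.* 163, 2006.
21. M. Talagrand. Free energy of the spherical mean field model. *Probab. Theory Relat. Fields* 134, 2006.
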